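\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\Exp}{\mathbb E}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bw}{\mathbf w}
\newcommand{\bb}{\mathbf b}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\sk}{\mathsf k}
\newcommand{\sg}{\mathsf g}
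\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ct}{ct}

\title[Mean $3$-torsion in class groups of biquadratic fields]
{Mean $3$-torsion in class groups of biquadratic fields and of correlated pairs of quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For each squarefree $d_0\ne1$ we determine, with a power-saving error, the
mean over $d$ of
$\#\Cl_{\Q(\sqrt d)}[3]\cdot\#\Cl_{\Q(\sqrt{d_0d})}[3]$.  It is the product
of the two Davenport--Heilbronn means unless $d_0=-3$, where Scholz
reflection raises it from $8/3$ to $10/3$.

We then let all three quadratic subfields vary.  Over biquadratic fields $K$
ordered by discriminant, the mean of $\#\Cl_K[3]$ is $64/27$ for real fields
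and $16/3$ for imaginary fields, as the Cohen--Lenstra--Martinet heuristics
predict.  The proof parametrizes pairs of binary cubic forms with
proportional discriminants by isotropic planes of Hermitian $3\times3$
matrices.  It combines effective equidistribution of $\mathrm{PU}_3$-periods
on $\mathrm{Spin}_8$ with an elementary bound in the cusp and a bilinear
estimate for $3$-torsion.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

At an odd prime, the class group of a biquadratic field is the direct sum of
the class groups of its three quadratic subfields.  The
Cohen--Lenstra--Martinet heuristics \cite{CL,CM} predict that the summands
behave independently, even though any two of the subfields determine the
third.  Xu and Zhu \cite{XZ} studied the basic case of this question, in
which $d_0$ is fixed and $\Q(\sqrt d)$ is compared with $\Q(\sqrt{d_0d})$.
They worked at the prime $2$ and proved, for imaginary pairs, that the two
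$4$-ranks are asymptotically independent.  This paper concerns the prime $3$,
where the original heuristics apply and genus theory gives no information.

Put
\[
 h_3(d)=\#\Cl_{\Q(\sqrt d)}[3],\qquad r(d)=h_3(d)-1,\qquad
 \bar r(d)=\begin{cases}1,&d<0,\\ 1/3,&d>0.\end{cases}
\]
Davenport and Heilbronn \cite{DH} proved that $r(d)$ has mean $\bar r(d)$ for
each sign.  The other established means include those of Datskovsky--Wright
for relative quadratic extensions \cite{DW2} and of Bhargava for $2$-torsion
in cubic fields \cite{Bh2}.  Lemke Oliver--Wang--Wood \cite{LOWW} found the
mean $3$-torsion for every transitive $2$-group that contains a
transposition; see also \cite{II}.  The Klein four-group, acting regularly,
contains none.  For biquadratic fields one has to average a product of class
numbers.

Little seems to have been known about such products.  Byeon \cite{By} proved
simultaneous indivisibility by $3$ for a positive proportion of $d>0$, and
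Komatsu \cite{Ko} constructed infinitely many simultaneously divisible pairs.
The moment estimate of Heath-Brown and Pierce \cite{HBP} bounds
$\sum_{|d|\le X}h_3(d)h_3(d_0d)$ by $X^{23/18+o(1)}$, while the predicted
order is $X$.

\subsection{Main results}

A \emph{local family} for $d_0$ is the set $\cF$ of squarefree integers
having a given sign and given classes in $\Q_p^\times/\Q_p^{\times2}$ for the
primes $p\mid6d_0$.  Write $\cF(X)=\{d\in\cF:|d|\le X\}$.  The numbers
$\bar r(d)$ and $\bar r(d_0d)$ are constant on $\cF$.

\begin{theorem}\label{thm:pairs}
There is an absolute constant $\delta>0$ such that, for every squarefree
$d_0\ne1$ and every local family $\cF$,
\[
 \frac1{\#\cF(X)}\sum_{d\in\cF(X)}h_3(d)h_3(d_0d)
 =O_{d_0}(X^{-\delta})+
 \begin{cases}
  (1+\bar r(d))(1+\bar r(d_0d)),&d_0\ne-3,\\
  10/3,&d_0=-3.
 \end{cases}
\]
\end{theorem}

The family of \cite{XZ} is a finite union of local families.  On it, the mean
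of $\#\Cl_{K}[3]$ for $K=\Q(\sqrt{d_0},\sqrt{-d})$ is therefore $4h_3(d_0)$.
The value $10/3$ agrees with Dutarte's probabilistic model \cite{Du} of
Scholz reflection.  In our proof the exception comes from the Tamagawa number
of $\mathrm{PGL}_3$.

\begin{theorem}\label{thm:biquad}
Order biquadratic fields $K$ by discriminant.  The mean of $\#\Cl_K[3]$ is
\[
 \Bigl(\frac43\Bigr)^3=\frac{64}{27}\quad\text{over real fields},
 \qquad
 2\cdot2\cdot\frac43=\frac{16}3\quad\text{over imaginary fields}.
\]
\end{theorem}

\begin{corollary}\label{cor:prop}
The biquadratic fields with class number prime to $3$ have lower density at
least $125/216$ among real fields, and at least $5/24$ among imaginary
fields.  In each signature, those for which all three quadratic subfields
have class number divisible by $3$ have positive lower density.
\end{corollary}

These results concern first mixed moments.  They do not give the full joint
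distribution of the $3$-parts, and they do not address the $2$-primary
conjectures of \cite{XZ}.

\subsection{Proof strategy and the bilinear estimate}

Theorem~\ref{thm:pairs} is a count of pairs $(f,g)$ of binary cubic forms
whose discriminants have a fixed ratio.  Suppose that $w_1,w_2$ span an
isotropic plane in the $8$-dimensional space of traceless Hermitian
$3\times3$ matrices.  Then the characteristic polynomial of $[w_1,w_2]$ and
the form $\det(sw_1+tw_2)$ have proportional discriminants.  This identity is
a form of the theorem of Heerema \cite{Hee} and Haile \cite{Hai} on the
centre of the Clifford algebra of a binary cubic.

For each value $z$ of the leading coefficient of $f$ we construct a lattice
on which this becomes an integral parametrization.  The number of pairs with
given $z$ is then a period over a $\mathrm{PU}_3$-orbit of volume about $z^3$
in an adelic quotient of $\mathrm{Spin}_8$.  Counting by periods is a
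familiar method; see \cite{BR,EV}.  The orbits equidistribute at a polynomial
rate by the theorem of Einsiedler--Margulis--Mohammadi--Venkatesh
\cite{EMMV}.  That theorem says nothing about the deep cusp.  There we use a
lattice-point argument based on the composition of cubic forms, in the spirit
of \cite{Bh1}.

Theorem~\ref{thm:pairs} is not uniform in $d_0$, so it cannot simply be
summed to give Theorem~\ref{thm:biquad}.  We show instead that decorrelation
for each fixed twist forces cancellation in arbitrary bilinear forms.  Fix
$\varepsilon\in\{\pm1,\pm2\}$ and put
\[
 \rho(n)=\mu^2(2n)\bigl(r(\varepsilon n)-\bar r(\varepsilon)\bigr).
\]
Let $A,B,N$ denote powers of $2$, let $a\sim A$ mean $A\le a<2A$, and set
\[
 \|\rho\|_{A,B}=\sup\Bigl\{\frac1{AB}\Bigl|\sum_{a\sim A}\sum_{b\sim B}
 \alpha(a)\beta(b)\rho(ab)\Bigr|:
 \sum|\alpha(a)|^2\le A,\ \sum|\beta(b)|^2\le B\Bigr\}.
\]
For given $N$, write $\Exp_A$ for the average over the factorizations $N=AB$.

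\begin{theorem}\label{thm:bilinear}
We have $\Exp_A\|\rho\|_{A,B}^2\to0$ as $N\to\infty$.
\end{theorem}

Extracting small primes in order to use pair correlations is the idea of
K\'atai \cite{Ka} and Bourgain--Sarnak--Ziegler \cite{BSZ}.  Their criterion
needs multiplicative coefficients.  We reach arbitrary $\alpha,\beta$ by
moving many primes, one at a time, from $b$ to $a$.

\subsection{Organization of the paper}

Section~\ref{sec:cusp} proves the bound in the cusp.
Section~\ref{sec:frames} constructs the parametrization, and
Section~\ref{sec:count} evaluates the mixed moment with divisibility
conditions.  Section~\ref{sec:bilinear} proves Theorem~\ref{thm:bilinear}.
The main results are deduced in Section~\ref{sec:proofs}.

The exponents $C$ and $\delta$ are absolute and may change from line to line.
In Sections~\ref{sec:cusp}--\ref{sec:count}, implied constants, terms $o(1)$
and the word ``bounded'' allow dependence on $d_0$.

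\section{Cubic classes and composition}\label{sec:cusp}

We attach a plane lattice to each cubic form, and a lattice over a fixed
quadratic algebra to each pair of forms.  The aim of this section is to show
that few pairs have an unusually short vector in one of these lattices.

\subsection{Binary cubic forms}

Let $f=f_0s^3+f_1s^2t+f_2st^2+f_3t^3$ have discriminant $\Delta(f)$, Hessian
$H_f=(f_1^2-3f_0f_2)s^2+\cdots$ and cubic covariant $J_f$.  Then
\begin{equation}\label{eq:syzygy}
 J_f^2+27\Delta(f)f^2=4H_f^3,\qquad \operatorname{disc}H_f=-3\Delta(f).
\end{equation}
If $D$ is the discriminant of a quadratic field, then $r(D)$ is the number of
$\SL_2(\Z)$-classes of irreducible integral forms of discriminant $D$.  There
are two classes for each cubic field, and their stabilizers are trivial
\cite{BST}.

We use three standard estimates.  First, for a local family $\cF$ and
squarefree $q$ prime to $6d_0$, the Davenport--Heilbronn theorem with local
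conditions \cite[Theorem~1.3]{BTT} gives
\begin{equation}\label{eq:DH}
 \sum_{d\in\cF(X),\ q\mid d}\bigl(r(d)-\bar r(d)\bigr)\ll q^CX^{1-\delta}.
\end{equation}
Second, if $D$ is fundamental or equal to $1$, then
\begin{equation}\label{eq:orders}
 \#\{\text{classes of integral forms of discriminant }Dn^2\}
 \ll h_3(D)\,n^{1/3+o(1)}.
\end{equation}
Indeed, class field theory bounds the number of maximal cubic rings of
discriminant $Dm^2$ by $h_3(D)m^{o(1)}$.  The orders of a cubic algebra $L$
are counted by $\zeta_L(s)\zeta(2s)\zeta(3s-1)/\zeta_L(2s)$ \cite{DW1}.

Third, let $\Gamma$ be a plane lattice with first minimum $\mu_1$.  Let
$\psi$ be a fixed smooth function of compact support, or the indicator of a
convex subset of a fixed disc.  Uniformly in the sublattice
$\Gamma'\subseteq\Gamma$,
\begin{equation}\label{eq:lattice}
 \sum_{0\ne v\in\Gamma'}\psi(v/Y)
 =\frac{Y^2}{\operatorname{covol}\Gamma'}\int\psi+O(Y/\mu_1).
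\end{equation}

\subsection{Cubic classes and their heights}

Fix an embedding $\overline\Q\subset\mathbb C$ and a finite set $S$ of
primes, which we enlarge when convenient.  Let $k$ be a quadratic field whose
discriminant has size $\asymp X$.  A \emph{cubic class} of $k$ is an element
$\beta\in k^\times/k^{\times3}$ whose norm is a cube and whose valuations
outside $S$ are divisible by $3$.

Choose $x$ with $x^3$ representing $\beta$, and let $\bar x$ be the cube root
of the conjugate for which $x\bar x\in\Q$.  Extend the bar semilinearly to
the line $kx$.  Let $I_\beta$ be the module of algebraic integers in $kx$.
It is locally generated by a unit outside $S$, and by an element of bounded
valuation at $S$.  Hence it has covolume $\asymp X^{1/2}$ for the norm
$\|y\|=\max(|y|,|\bar y|)$.  Define the \emph{height} $T(\beta)$ by
\[
 \min_{0\ne y\in I_\beta}\|y\|=X^{1/4}T(\beta)^{-1/2}.
\]
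Then $1\ll T(\beta)\le X^{1/2}$, and the second minimum is
$\asymp X^{1/4}T(\beta)^{1/2}$.  If $\beta\ne1$, then $y^3\ne\bar y^3$ for
all $y\ne0$.

Let $f$ be irreducible of fundamental discriminant $D$, with $|D|\asymp X$,
and put $\sigma=\sqrt{-27D}$.  By \eqref{eq:syzygy} there are linear forms
$\ell_f,\bar\ell_f$ with algebraic integer coefficients such that
\[
 \ell_f\bar\ell_f=H_f,\qquad \ell_f^3+\bar\ell_f^3=J_f,\qquad
 \ell_f^3-\bar\ell_f^3=\sigma f.
\]
Since $H_f$ is primitive at every $p\ge5$, the values of $\ell_f^3$ define a
cubic class $\beta_f\ne1$ of $\Q(\sigma)$.  Comparison of covolumes shows
that $\ell_f(\Z^2)$ has bounded index in $I_{\beta_f}$.  The pair
$\beta_f^{\pm1}$ determines the cubic field of $f$.

Now fix $\nu\in\Q^\times$, either $1$ or a nonsquare.  Put
\[
 k=\Q(\sigma),\qquad k'=\Q(\sigma\sqrt\nu),\qquad F=\Q[t]/(t^2-\nu).
\]
Let $\beta,\beta'$ be nontrivial cubic classes of $k,k'$, with cube roots
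$x,x'$.  If $\nu=1$, assume that $\beta'\ne\beta^{\pm1}$.  For
$\kappa\in(k\otimes F)^\times$, let $\kappa_\pm$ be its images under
$t\mapsto\pm\sqrt\nu$.  We call
\begin{equation}\label{eq:composite}
 x_2=\kappa_+xx',\qquad \bar x_2=\bar\kappa_+\bar x\bar x',\qquad
 x_3=\kappa_-x\bar x',\qquad \bar x_3=\bar\kappa_-\bar xx'
\end{equation}
a \emph{composite} if these numbers are algebraic integers.  Define
$T(\beta,\beta')$ by
\[
 \min\|x_2\|\,\|x_3\|=X^{1/2}T(\beta,\beta')^{-1/2}.
\]
For $\nu=1$ this gives $T(\beta,\beta')=T(\beta\beta')T(\beta/\beta')$.  We
always have $x_i^3\ne\bar x_i^3$ for $i=2,3$.  When $F$ is a field, equality
would make $\beta\beta'$ a cube in $kF$, and the norm to $k$ would give
$\beta=1$.

The class group of $F$ is finite.  So we can multiply any $\kappa$ by an
element of $F^\times$ to obtain a composite that generates an
$\cO_F$-module of bounded index in its saturation.  Call such a composite
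\emph{primitive}.  It minimizes $\|x_2\|\|x_3\|$ on its $F$-line up to a
bounded factor.  Let $S$ contain the primes below $11$, those occurring in
$\nu$, and those dividing the possible indices.  For a primitive composite
and $i=2,3$, at every place above $p$,
\begin{equation}\label{eq:primitive}
 \begin{aligned}
 &\|x_i\|_p\asymp1&&(p\in S),\\
 &\|x_i\|_p=1&&(p\notin S,\ p\nmid D),\\
 &|x_i|_p=|\bar x_i|_p\in\{1,p^{-1/2}\}&&(p\notin S,\ p\mid D).
 \end{aligned}
\end{equation}

\begin{lemma}\label{lem:common}
Let $\nu$ be a nonsquare, and let $f,g$ be irreducible of fundamental
discriminants $D,\nu D$.  Suppose that nonzero $v,v'\in\Z^2$ satisfy
$H_f(v)=H_g(v')$, and that $J_f(v)\equiv J_g(v')\pmod p$ for all $p\mid D$
outside $S$.  Then $(\beta_f,\beta_g)$ has a composite with
\[
 \|x_2\|\,\|x_3\|\ll\max(\|\ell_f(v)\|,\|\ell_g(v')\|).
\]
\end{lemma}

\begin{proof}
In \eqref{eq:composite} take $x=\ell_f(v)$, $x'=\ell_g(v')$ and
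$\kappa_+=\bar x^3+\bar x'^3$.  This is nonzero because $\bar x^3\notin\Q$.
From $x\bar x=x'\bar x'$ we get
\[
 (x_2x_3,\ \bar x_2\bar x_3,\ \bar x_2x_3,\ x_2\bar x_3)
 =c\,(\bar x,\ x,\ x',\ \bar x'),\qquad
 c=H_f(v)^3\bigl(J_f(v)+J_g(v')\bigr).
\]
Rescale $\kappa$ to make the composite primitive.  This changes only
$c\in\Q^\times$, and at every place
$\|x_2\|\|x_3\|=|c|\max(\|x\|,\|x'\|)$.  By \eqref{eq:primitive},
$|c|_p\gg1$ for $p\in S$.

If $|c|_p<1$ for some $p\notin S$, then $p\mid D$, the numbers $x,x'$ are
units, and $|x_2|_p=p^{-1/2}$.  The last condition gives
$(x_2/\bar x_2)^3\equiv-1$, that is, $\bar x^3\equiv-x'^3$.  Hence
$J_f(v)\equiv-J_g(v')\not\equiv0$, contrary to the hypothesis.  The product
formula now gives $|c|\ll1$.
\end{proof}

\subsection{Counting pairs of large height}

\begin{proposition}\label{prop:cusp}
Let $T\gg1$ and $T'\gg T^2$.  The number of triples $(D,\beta,\beta')$ as
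above with $T(\beta),T(\beta')\le T$ and $T(\beta,\beta')\ge T'$ is at most
$X^{1+o(1)}T/T'$.
\end{proposition}

\begin{proof}
\emph{Invariants.}
Take a primitive composite with $\|x_2\|\|x_3\|\ll(X/T')^{1/2}$.  If $F$ is a
field, multiplication by a unit gives $\|x_2\|\asymp\|x_3\|$.  For
$0\ne x_1\in I_\beta$ and each cyclic permutation $(i,j,l)$ of $(1,2,3)$, put
\begin{gather*}
 \sigma A_i=x_i^3-\bar x_i^3,\qquad
 \sigma M=x_1x_2x_3-\bar x_1\bar x_2\bar x_3,\qquad
 \sigma U_i=x_i^2\bar x_j\bar x_l-\bar x_i^2x_jx_l,\\
 a_i=x_i\bar x_i,\qquad P_i=x_j\bar x_l,\qquad R=A_1A_2A_3-M^3,\\
 \Phi(n)=A_1n_1^3+A_2n_2^3+A_3n_3^3-3Mn_1n_2n_3.
\end{gather*}
Then $M\in\Q$.  The vectors $A$ and $U$ lie in $\Q\times F$, where an element
of $F$ is identified with its two images.  All three have bounded
denominators, and no $A_i$ is zero.  Expansion gives
\begin{equation}\label{eq:identities}
 \begin{gathered}
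 A_iU_jU_l-MU_i^2=Ra_i,\qquad P\times\bar P=-\sigma U,\\
 \Phi(sP-t\bar P)=-\sigma^2R\,(s^3-t^3).
 \end{gathered}
\end{equation}

\emph{Choice of $x_1$.}
Put $y=\bar x_2\bar x_3\in I_\beta$ and $y'=\bar x_2x_3\in I_{\beta'}$, and
let
\[
 \cN=D\,y\bar y\,\sigma^2A_2A_3\,(y^3-\bar y^3)^2(y'^3-\bar y'^3)^2
 \prod_{p\in S}p .
\]
This is a nonzero integer of size $X^{O(1)}$.  Let $c$ be the product of the
primes $p\mid D$ outside $S$ at which both $x_2$ and $x_3$ are nonunits.

Regard $R$ as a binary cubic form on $I_\beta$:
\[
 \sigma^3R=\sigma^2A_2A_3\,(x_1^3-\bar x_1^3)-(\bar yx_1-y\bar x_1)^3 .
\]
In characteristic other than $3$, the right side vanishes identically in
$(x_1,\bar x_1)$ only if $y=\bar y=\sigma^2A_2A_3=0$.  This is impossible
when $(x_2,\bar x_2)$ and $(x_3,\bar x_3)$ are nonzero, since $y=\bar y=0$
makes exactly one entry of each pair vanish.  Thus the coefficients have norm
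$\asymp\|x_2\|^3\|x_3\|^3$ at infinity and at the primes of $S$.  Also $R$ is
a nonzero form modulo each $p\nmid D$ outside $S$.

For $p\mid D$ outside $S$, the form $A_1$ has discriminant of valuation one,
so it is not a multiple of a cube modulo $p$.  If $R\equiv0$ identically,
then the linear form $M$ vanishes modulo $p$.  This means that
$y\in pI_\beta$, so $p\mid c$.

We may therefore ask that $x_1$ satisfy the following conditions:
\begin{enumerate}[\upshape(a)]
\item $|Ra_1|\gg X^{-3/2}\|x_1\|^5\|x_2\|^3\|x_3\|^3$, and $v_p(Ra_1)$ is
bounded for $p\in S$;
\item $p\nmid A_1a_1$ for $p\mid c$, and $p\nmid Ra_1$ for the other primes
$p\mid\cN$ outside $S$.
\end{enumerate}
Condition (b) excludes at most five of the $p+1$ lines modulo $p$.  Apply
inclusion--exclusion over $X^{o(1)}$ sublattices together with
\eqref{eq:lattice}.  This produces such an $x_1$ with
$\|x_1\|\le X^{1/4+o(1)}T^{1/2}$.  The conditions are homogeneous, so we may
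take $x_1$ primitive in $I_\beta$.

\emph{Congruences for $U$.}
For $p\mid c$ we have $v_p(A_2)=v_p(A_3)=1$, $p\mid M$ and $p\mid U$.  Hence
$v_p(R)=2$.  The first identity in \eqref{eq:identities} shows that $U/c$ is
primitive at the primes $p\mid\cN$ outside $S$, and has bounded content at
$S$.

Let $p\nmid\cN$.  Then $x_2,\bar x_2,x_3,\bar x_3$ are units, and
$(x_1,\bar x_1)\not\equiv0$.  If $U_2\equiv U_3\equiv0$, then
$y'^3\equiv\bar y'^3$, which is excluded.  So $U$ is primitive at $p$.  If
$p$ divided both $R$ and $M$, it would divide $A_1$, and we would get
$y^3\equiv\bar y^3$.  This too is excluded.

Let $R_1$ be the largest positive divisor of $R$ prime to $\cN$.  Then
$R_1\asymp|R|/c^2$, and $A_1,A_2,A_3,M$ are units modulo $R_1$.  The
congruences $A_iU_jU_l\equiv MU_i^2$ make each $U_i$ a unit and give
\[
 (U_2/U_1)^3\equiv A_2/A_1,\qquad U_3\equiv MU_1^2/(A_1U_2)\pmod{R_1}.
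\]
So $U/c$ lies in one of $X^{o(1)}$ lattices determined by $(A,M,R_1)$.  Each
has covolume $\asymp R_1^2$ and consists of the multiples of one vector
modulo $R_1$.  There are $X^{o(1)}$ possibilities for $R_1$ when $(A,M)$ is
given.

\emph{Recovering the triple.}
Let $U^\perp\subset\Q\times F$ be the plane $\sum n_iU_i=0$.  The map
\begin{equation}\label{eq:perp}
 k'x'\longrightarrow U^\perp,\qquad
 x_0\longmapsto n=\sqrt\nu\,(x_0P-\bar x_0\bar P)/\sigma,
\end{equation}
is $\Q$-linear.  It is bijective because $n\times\bar P=-\sqrt\nu\,x_0U$.  By
\eqref{eq:identities}, it carries $\Phi|_{U^\perp}$ to a nonzero multiple of
$x_0^3-\bar x_0^3$.  Thus $(A,M)$ and the line $\Q U$ determine $k'$, hence
$D$, and $\beta'^{\pm1}$.

In a basis with cross product $U$, the form $\Phi|_{U^\perp}$ has
discriminant $-27\sigma^2R^4$.  This determines $\pm U$, hence $a_1$, and
then $x_1^3$ up to two choices.  It therefore suffices to count the data
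$(A,M,\Q U)$.

\emph{The count.}
Fix $c$ and dyadic sizes $\lambda_i\asymp\|x_i\|$, and put
$\Lambda=\lambda_1\lambda_2\lambda_3$.  Then
\[
 |A_i|\ll\frac{\lambda_i^3}{X^{1/2}},\qquad
 |M|\ll\frac{\Lambda}{X^{1/2}},\qquad
 |U_i|\ll\frac{\lambda_i\Lambda}{X^{1/2}},\qquad
 R_1\asymp\frac{\Lambda^3}{c^2X^{3/2}}.
\]
Since the $A_i$ are nonzero, $\Lambda\gg X^{1/2}$.  As $c$ divides $A_2$ and
$A_3$, there are $O(\Lambda^4X^{-2}c^{-2})$ choices of $(A,M)$.

Fix one such choice and one of its lattices.  If the vectors $U/c$ that occur
span three dimensions, comparison of volumes bounds their number by
$O(cX^{3/2}\Lambda^{-2})$.

Suppose that they span a plane, with primitive normal vector $n$.  Write $n$
as in \eqref{eq:perp} for one of the triples.  The vector $x_0U$ has bounded
denominator, so a bounded multiple of $cx_0$ lies in $I_{\beta'}$.  Hence
$\|x_0\|\gg X^{1/4}T^{-1/2}/c$.  By (a) and \eqref{eq:identities}, at least
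one $|U_i|$ has the order of its upper bound.  The formula for
$n\times\bar P$ and its conjugate then give
\[
 \max_i\lambda_i|n_i|\gg\|x_0\|\Lambda X^{-1/2}
 \gg\Lambda X^{-1/4}T^{-1/2}/c .
\]
Up to a fixed factor, the cross product of two of the vectors $U/c$ is an
integer multiple of $R_1n$.  Its $i$-th coordinate is
$O(\Lambda^3/(\lambda_ic^2X))$, so the integer is
$O(cX^{3/4}T^{1/2}/\Lambda)$.  This bounds the normalized area of the
symmetric convex hull of the vectors, and hence their number.

Put $u=\Lambda X^{-3/4}$, so that $u^2\le X^{o(1)}T/T'$.  Summing over $c$
and the dyadic sizes gives
\[
 X^{1+o(1)}\max_u\,(u^4+u^2+u^3T^{1/2})\le X^{1+o(1)}T/T'.\qedhere
\]
\end{proof}

For nonsquare $\nu$, call a pair of irreducible forms $(f,g)$ of fundamental
discriminants $D,\nu D$ \emph{$T$-exceptional} if $T(\beta_f)>T$, or
$T(\beta_g)>T$, or $T(\beta_f,\beta_g)>T^2$.

\begin{corollary}\label{cor:cusp}
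We have $\sum_{|D|\le X}h_3(D)^2\le X^{1+o(1)}$.  For $T\ge1$, there are at
most $X^{1+o(1)}T^{-1/2}$ classes of $T$-exceptional pairs with
$|D|\asymp X$.
\end{corollary}

\begin{proof}
Suppose that $f$ is irreducible and $T(\beta_f)\asymp T$.  Using nearly
reduced bases of $\ell_f(\Z^2)$, we find $\gg T$ forms in its class with
$|f_i|\ll X^{1/4}T^{i-3/2}$ and $f_0\ne0$.  There are $O(X)$ such forms, and
hence $O(X/T)$ such classes.

Two forms of discriminant $D$ with different cubic fields generate a group
$(\Z/3\Z)^2$ of cubic classes.  Let $T_0\le T_1\le T_2\le T_3$ be the heights
of its four subgroups of order $3$.  Apply Proposition~\ref{prop:cusp} with
$\nu=1$ to the first two, taking $T=T_1$ and $T'=T_2T_3$.  In each dyadic
range there are at most $X^{1+o(1)}/T_3$ such groups.

Let $r_T(D)$ count the classes with $T(\beta_f)>T$.  We have shown that
$\sum r(D)^2\le X^{1+o(1)}$ and $\sum r_T(D)^2\le X^{1+o(1)}/T$, where
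$|D|\asymp X$.  The Cauchy--Schwarz inequality now bounds the exceptional
pairs of the first two kinds.  Proposition~\ref{prop:cusp} with $T'=T^2$
bounds the rest.
\end{proof}

\section{From pairs of cubic forms to isotropic frames}\label{sec:frames}

Fix $d_0\ne1$ and a local family $\cF$.  From now on $S$ is the set of primes
dividing $6d_0$.  For $d\in\cF$, the fields $\Q(\sqrt d)$ and
$\Q(\sqrt{d_0d})$ have discriminants $D$ and $\nu D$, where
$\nu\in d_0\Q^{\times2}$ is an $S$-unit independent of $d$.  This section
describes the pairs of forms with these discriminants as orbits of a unitary
group.

\subsection{The invariant map}

Let $\mathcal Z$ be the variety of pairs $(f,g)$ with
$\Delta(g)=\nu\Delta(f)$, and write $D=\Delta(f)$.  Let $\cB$ be the
subvariety of pairs $(f^\circ,g^\circ)$ with $f^\circ=s^3-xst^2-yt^3$.  A
point of $\mathcal Z$ with $f_0\ne0$ has unique coordinates $(z,n,\bb)$,
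where $\bb=\bb(f,g)=(f^\circ,g^\circ)\in\cB$ and
\[
 f(s,t)=zf^\circ(s+nt,t),\qquad g=zg^\circ .
\]
Thus $z=f_0$ and $n=f_1/3f_0$.  The Leray forms of the two hypersurfaces
satisfy
\begin{equation}\label{eq:jacobian}
 \omega_{\mathcal Z}=\pm3z^3\,dz\wedge dn\wedge\omega_\cB .
\end{equation}

Put $e=-\nu/3$ and $E=\Q[\epsilon]/(\epsilon^2-e)$.  Give $M_3(E)$ the
involution $(w^*)_{ij}=\overline{w_{4-j,4-i}}$.  Let $V$ be the space of
traceless matrices with $w^*=w$, with quadratic form $Q(w)=\frac12\tr w^2$.
Let $\bH=\mathrm{PU}_3$ act on $V$ by conjugation, and put
$\bG=\mathrm{Spin}(V)$.  The fundamental group of $\bH$ has odd order, so
$\bH$ embeds in $\bG$.

A \emph{frame} is a basis $\bw=(w_1,w_2)$ of a totally isotropic plane
$\Pi\subset V$.  Frames form a homogeneous space $\cM$ for $\bG$, of
dimension $13$.  Put
\[
 \sk=\epsilon[w_1,w_2]\in V,\qquad
 \pi(\bw)=\bigl(\det(s-t\sk),\ \nu\det(sw_1+tw_2)\bigr).
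\]
Everything here is defined over $\Z[1/6d_0]$.  Let $\cB^\circ\subset\cB$ be
the open set on which $g^\circ\ne0$ and $(x,H_{g^\circ})\ne0$.  It contains
the locus $\Delta\ne0$.

\begin{lemma}\label{lem:torsor}
The map $\pi$ takes values in $\cB$.  Over $\cB^\circ$ it is an
$\bH$-torsor, and the frames above $\cB^\circ$ generate the matrix algebra.
The complement of $\pi^{-1}(\cB^\circ)$ in $\cM_\Q$ has codimension at least
two.
\end{lemma}

\begin{proof}
Work over a strictly henselian local ring, and use the action of $\GL_2$ to
make $\det w_1$ a unit.  Since $w_1^3=\det w_1$, we may conjugate $w_1$ to
$\alpha\diag(1,\zeta,\zeta^2)$, with $\zeta$ a primitive cube root of unity.
The diagonal of $w_2$ is a multiple of $w_1$, which we subtract.

Index rows and columns by $\Z/3\Z$.  Let $p_i,p_i'$ be the entries of $w_2$
in positions $(i+1,i+2)$ and $(i+2,i+1)$.  The equation $Q(w_2)=0$ says that
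$p_ip_i'=\lambda\zeta^{-i}+\mu\zeta^i$ for some $\lambda,\mu$.  Put
$u=\prod p_i$ and $u'=\prod p_i'$.  Then $uu'=\lambda^3+\mu^3$, and
\begin{equation}\label{eq:diagonal}
 \begin{gathered}
 \det(sw_1+tw_2)=\alpha^3s^3-3\alpha\lambda st^2+(u+u')t^3,\\
 \tfrac12\tr[w_1,w_2]^2=9\alpha^2\mu,\qquad
 \det[w_1,w_2]=\alpha^3(\zeta-\zeta^2)^3(u-u').
 \end{gathered}
\end{equation}
The relation $uu'=\lambda^3+\mu^3$ is therefore equivalent to
$\Delta(g^\circ)=\nu\Delta(f^\circ)$.

A point of $\cB$ and a choice of $\alpha$ determine $\lambda,\mu,u,u'$.  Over
$\cB^\circ$ we may assume that $\lambda$ or $\mu$ is a unit.  Then two of the
products $p_ip_i'$ are units, say those with $i=0,1$.  A unique diagonal
conjugation gives $p_0=p_1=1$, after which the equations have a unique
solution.  This proves the torsor assertion, and these matrices visibly
generate.

On $\det w_1\ne0$, the equations $\lambda=\mu=0$ define a set of codimension
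two.  It remains to consider $g^\circ=0$, which forces $w_1$ to be nilpotent.
For regular nilpotent $w_1$, the form $\tr(w_1^2w_2)$ is nonzero on
$w_1^\perp$, and so on its irreducible isotropic cone.  Hence $g^\circ=0$
contains no divisor.
\end{proof}

The only units on $\cM$ are constants, because $\bG$ is semisimple.  By the
lemma, invariant gauge forms can therefore be normalized so that
\begin{equation}\label{eq:gauge}
 \omega_\cM=\omega_\bH\wedge\pi^*\omega_\cB .
\end{equation}
All local measures below come from these forms.  The divisor $\Delta=0$ on
$\cB$ is a product of two geometrically irreducible varieties.  By the lemma,
the divisor $\Delta=0$ on $\cM$ is also geometrically irreducible, and it is
reduced.

\begin{lemma}\label{lem:rational}
Consider points $\bb$ with $\Delta\ne0$.  Every such real point lies in
$\pi(\cM(\R))$.  If $p\in S$ and $f,g$ are forms over $\Z_p$ of fundamental
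discriminants $D,\nu D$, then $\bb(f,g)\in\pi(\cM(\Q_p))$.  If
$\bb\in\cB(\Q)$ lies in $\pi(\cM(\Q_v))$ for every $v$, then its fibre in
$\cM(\Q)$ is a single free $\bH(\Q)$-orbit.
\end{lemma}

\begin{proof}
The last assertion is the Hasse principle for adjoint groups
\cite[Theorem~6.22]{PR}.  For the others, twist by the fibre over $\bb$.
This gives an algebra with unitary involution over $E\otimes\Q_v$ that
contains a frame with invariants $\bb$.  We must show that the twist is
trivial.  Over $\R$, a nontrivial twist has $Q$ definite and contains no
frame.

Over $\Q_p$, a nontrivial twist requires $E$ to split, and it is given by a
division algebra.  Then neither $f$ nor $g$ has a root in $\Q_p$.  Their
discriminants are fundamental, so both define the unramified cubic extension.
Thus $\nu$ is the square of a unit.  As $E$ splits, $-3$ is a square too.
These conditions imply $p\nmid6d_0$.
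\end{proof}

\subsection{The orthogonal complement of a frame}

Suppose that $\pi(\bw)=\bb(f,g)$.  Define linear maps to $V$ by
\[
 j(s,t)=z\bigl((s+nt)\sk+t(\sk^2-\tfrac13\tr\sk^2)\bigr),\qquad
 j'(s,t)=z(\sk w+w\sk),\quad w=sw_1+tw_2 .
\]
For $w_3\in\Pi^\perp$, define vectors $v,v'$ by
\begin{equation}\label{eq:vv}
 \tr(w_3\,j(\cdot))=\det(v,\cdot),\qquad
 \tr(w_3\,j'(\cdot))=\det(v',\cdot).
\end{equation}

\begin{lemma}\label{lem:complement}
We have $H_f(v)-H_g(v')=D\,Q(w_3)$.  If $D\ne0$, then $(v,v')=0$ only for
$w_3\in\Pi$.  There are a fixed sign and a fixed finite set $S'\supseteq S$
such that
\[
 J_f(v)\equiv\pm J_g(v')\pmod p
\]
whenever $p\notin S'$, $p\mid D$, $z\in\Z_p^\times$, $\bw\in\cM(\Z_p)$ and
$w_3$ is $p$-integral.
\end{lemma}

\begin{proof}
For $w\in\Pi$, cyclicity of the trace gives $\tr(\sk w)=\tr(\sk w^2)=0$.  In
the coordinates of \eqref{eq:diagonal}, $\tr(\sk^2w_1)$ is a multiple of
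$\sum p_ip_i'=0$, and $\frac12\tr[w_1^2,w_2]^2=9\alpha^4\lambda$.  With the
Cayley--Hamilton theorem for $\sk$, these formulas show that the images of
$j$ and $j'$ are orthogonal to each other and to $\Pi$.  They also give
\[
 Q\circ j=H_f/3,\qquad Q\circ j'=-H_g/3\nu .
\]
If $D\ne0$, then $\Pi^\perp/\Pi$ is the orthogonal sum of these two binary
spaces.  The dual of a binary form $Q_0$ under the determinant pairing is
$-Q_0/\operatorname{disc}Q_0$.  This proves the first two assertions.

The quantities $z^{-6}J_f(v)$ and $z^{-6}J_g(v')$ are polynomials in
$(\bw,w_3)$ alone.  By the first assertion and \eqref{eq:syzygy}, their
squares agree on the divisor $\Delta=0$.  That divisor is geometrically
irreducible, so the two polynomials agree on it up to one fixed sign.  The
same then holds modulo all large primes.
\end{proof}

\subsection{Integral orbits}

Let $z$ be a positive integer and $p\notin S$.  Let $L_z\subset V(\Q_p)$ be
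the lattice of matrices
\[
 w=\begin{pmatrix}a&b/z&u/z\\ c&-a-\bar a&\bar b/z\\ zu'&\bar c&\bar a
 \end{pmatrix},\qquad
 \begin{aligned}a&=a_0+a_1\epsilon,\\ b&=b_0+zb_1\epsilon,\\
 c&=zc_0+c_1\epsilon,\end{aligned}
\]
whose eight coordinates $a_i,b_i,c_i,u,u'$ lie in $\Z_p$.  In these
coordinates
\[
 Q=3a_0^2+ea_1^2+2b_0c_0+2eb_1c_1+uu' ,
\]
independently of $z$.  Thus $L_z=t_zL_1$, where $t_z\in\bG(\Q)$ is the value
at $z$ of a coroot.  It divides $b_0,u$ by $z$ and multiplies $c_0,u'$ by
$z$.

Put $\cM_z=t_z\cM(\Z_p)$, and let $K_z$ be the stabilizer of $L_z$ in
$\bH(\Q_p)$.  Let $m_p(\bb)$ be the number of $K_z$-orbits in
$\cM_z\cap\pi^{-1}(\bb)$.  Write $\ct(g)$ for the content of $g$, and
$z^\sharp$ for the largest powerful divisor of $z$.

\begin{proposition}\label{prop:local}
The following statements hold uniformly in $p\notin S$ and $z$.
\begin{enumerate}[\upshape(i)]
\item If $\bw\in\cM_z$, then $\pi(\bw)=\bb(f,g)$ for a $p$-integral pair with
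$f_0=z$.  The maps $j,j'$ send $\Z_p^2$ into $L_z$.
\item Let $(f,g)$ be $p$-integral with $f_0=z$.  Suppose that $p\nmid D$, or
that $p\,\|\,D$ and $p\nmid z$.  Then $m_p(\bb(f,g))=1$, and $\bb(f,g)$
determines $n$ modulo $\Z_p$.
\item $\vol K_z\asymp|z|_p^3$.
\item If $(f,g)$ is $p$-integral with $f_0=z$ and $D\ne0$, then
\[
 m_p(\bb(f,g))\ll(1+v_p(zD))^2\,|\ct(g)^2z^\sharp|_p^{-1}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose first that $p\nmid z$.  Part (i) is clear.  In (ii), the pair gives a
point of $\cB^\circ(\Z_p)$.  Lemma~\ref{lem:torsor} and Lang's theorem
provide an integral frame above it.  Any two such frames are conjugate under
$\bH(\Z_p)$.  So for (i) and (ii) we may assume that $p\mid z$.

(i) Put $\cO=\Z_p[\epsilon]$, adjoin a formal square root of $z$, and let
$\mathsf d=\diag(\sqrt z,1,1/\sqrt z)$.  Call the position $(i,j)$ even or
odd according to the parity of $i+j$.  Let $\mathcal R$ be the ring of
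matrices with even entries in $\cO$ and odd entries in $\sqrt z\,\cO$.  Then
\[
 L^0:=\{w\in V(\Q_p):\mathsf dw\mathsf d^{-1}\in\mathcal R\}
 =\{w\in L_z:b_0\equiv c_1\equiv0\bmod z\}.
\]
For $w\in L_z$ put $\tilde w=\sqrt z\,\mathsf dw\mathsf d^{-1}$.  Its odd
entries are $b,c,\bar b,\bar c$, and its even entries lie in $\sqrt z\,\cO$.
Every term of the determinant contains an even entry, so $z\det w\in\Z_p$.

The matrix $\tilde\sk=\epsilon[\tilde w_1,\tilde w_2]$ lies in $\mathcal R$.
Modulo $z$, its even entries are those of $\kappa\diag(1,-2,1)$, where
\[
 \kappa=e\bigl(b_0(w_1)c_1(w_2)-b_0(w_2)c_1(w_1)\bigr).
\]
Take $n=\kappa/z$.  Then $f=z^{-2}\det(zs-t(\tilde\sk-\kappa))$ is integral,
with $f_1=3\kappa$.  Block multiplication shows that
\[
 z^{-1}(\tilde\sk-\kappa)(\tilde\sk+2\kappa)\in\mathcal R,\qquad
 z^{-1/2}(\tilde\sk\tilde w+\tilde w\tilde\sk+\kappa\tilde w)\in\mathcal R .
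\]
Hence $j(s,t)$ and $j'(s,t)+\kappa(sw_1+tw_2)$ lie in $L^0$ for
$s,t\in\Z_p$.

(ii) Here $p\nmid D$, so $\kappa=f_1/3$ is a unit.  The monic polynomial
$z^3f^\circ(s/z,1)$ is congruent to $(s-\kappa)^2(s+2\kappa)$ modulo $z$.
This determines $\kappa$ modulo $z$, and so $n$ modulo $\Z_p$.

For uniqueness, let $\bw\in\cM_z$ have these invariants.  Over a residue
field, $\tilde\sk$ generates the idempotent $\diag(0,1,0)$.  The middle
columns of $\tilde w_1,\tilde w_2$ are independent, and so are the middle
rows.  By Nakayama's lemma these matrices generate $M_3(\cO[\sqrt z])$.  Thus
$\bw$ determines $L^0$, and hence $L_z=L^0+\Z_pw_1+\Z_pw_2$.  An element of
$\bH(\Q_p)$ carrying one such frame to another therefore lies in $K_z$.

For existence, let $\theta$ be the root of $z^3f^\circ(s/z,1)$ that is simple
modulo $p$.  We seek $sw_1+tw_2$ with $a=0$, $b_0=s$ and $c_1=\kappa't/e$.
The unknowns are a unit $\kappa'$ and two linear forms $u,u'$ in $s,t$.  The
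equation $Q=0$ can be solved by linear forms $c_0,b_1$ that depend
polynomially on $u,u'$ and $1/\kappa'$.  Modulo $z$,
\[
 z\det(sw_1+tw_2)\equiv u's^2-e^{-1}\kappa'^2ut^2,\qquad
 \det(\theta-z\sk)\equiv(\theta-\kappa')^2(\theta+2\kappa').
\]
By Hensel's lemma in five variables, we can make the first expression equal
to $g/\nu$ and the second equal to zero, with $\kappa'\equiv-\theta/2$.  Both
$\det(s-z\sk)$ and $z^3f^\circ(s/z,1)$ now have the form
$(s-\theta)(s^2+\theta s+m)$, with $m\equiv\theta^2/4$ and discriminant
\[
 (2\theta^2+m)^2(\theta^2-4m)=z^2D .
\]
This equation has only one such solution $m$, so the polynomials agree.

(iii) Modulo $p$, the discriminant $D$ is a polynomial of bounded degree on
$\cM$.  By (ii) it is nonzero at some rational point.  So the frames in
$\cM_z$ with $p\nmid D$ have measure $\asymp1$.  By (ii) and
\eqref{eq:jacobian}, their image in $\cB(\Q_p)$ has measure
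$\asymp|z|_p^{-3}$.  Each fibre is one $K_z$-orbit, and \eqref{eq:gauge}
gives the claim.

(iv) Put $i=v_p(\ct g)$.  Using $\GL_2(\Z_p)$, choose a frame in the fibre
with $v_p(z\det w_1)=i$.  Then $m_p$ counts the lattices $L=hL_z$, with
$h\in\bH(\Q_p)$, in which $\bw$ is part of a basis.  Let $\mathsf T$ be the
centralizer of $w_1$ in $\bH(\Q_p)$, a torus of dimension two.  Let
$\mathsf T_0$ be its maximal compact subgroup, and $\mathsf T_L$ the
stabilizer of $L$.

By Lemma~\ref{lem:torsor} and the Nullstellensatz, the words in $zw_1',zw_2'$
span a lattice between $(zD)^{O(1)}M_3(\cO)$ and $M_3(\cO)$, for every
$\bw'\in\cM_z$ in the fibre.  An element relating two such frames therefore
has adjoint eigenvalues of valuation $O(1+v_p(zD))$.  Consequently
\[
 m_p\ll(1+v_p(zD))^2\sum_L[\mathsf T_0:\mathsf T_L],
\]
where $L$ runs over the $\mathsf T$-orbits of lattices $hL_z$ that contain
$w_1$ as a primitive vector.

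Give $\mathsf T$ the measure that is self-dual for the trace form.  The
discriminant of $w_1$ is $-27(\det w_1)^2$.  By the Weyl integration formula,
the primitive vectors of $L_z$ in $\Z_p^\times\bH(\Q_p)w_1$ have Leray measure
\[
 \asymp|\det w_1|_p^2\sum_L\frac{\vol K_z}{\vol\mathsf T_L}
\]
on the cone $Q=0$.  This measure is $O(1)$.  It is $O(1/p)$ if $i\ge1$, since
$z\det$ is not identically zero on the cone modulo $p$.  Also
$\vol\mathsf T_0\ll1$.  If $3\nmid v_p(\det w_1)$, then $\Q_p[w_1]$ is
totally ramified and $\vol\mathsf T_0\ll1/p$.  By (iii),
$\sum_L[\mathsf T_0:\mathsf T_L]\ll p^{2i+v_p(z)}$.  When $v_p(z)=1$, one of
the two extra factors $1/p$ is available.  This proves (iv).
\end{proof}

\section{Equidistribution and the mixed moment}\label{sec:count}

This section proves the following refinement of Theorem~\ref{thm:pairs}.  Put
$\tau=3$ if $d_0=-3$, and $\tau=1$ otherwise.

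\begin{theorem}\label{thm:level}
For every squarefree $q$ prime to $6d_0$,
\[
 \sum_{d\in\cF(X),\ q\mid d}
 \bigl(r(d)r(d_0d)-\tau\,\bar r(d)\bar r(d_0d)\bigr)
 \ll_{d_0}q^CX^{1-\delta},
\]
where $C$ and $\delta>0$ are absolute.
\end{theorem}

The discriminants $D$ that occur are those of a given sign with $q\mid D$ and
$D\in\Sigma_p$ for all $p$.  Here $\Sigma_p\subset\Z_p$ is compact and open,
and $\Sigma_p=\{v_p(D)\le1\}$ for $p\notin S$.  Call this set $\mathcal D$.
Put
\[
 T=X^\eta,\qquad Z=X^{1/4}T^3,
\]
where $\eta>0$ is a small absolute constant.  Let $0\le\vartheta\le1$ be
smooth and supported in $\pm[\frac12,3]$, with the sign of $\mathcal D$, and
let $\vartheta^{(i)}\ll T^i$.  We may assume that $q\le X$ and that $X$ is
large.

\subsection{Weights}

Choose nonnegative $\psi_\pm\in C_c^\infty(\R_{>0}\times\R)$ such that
$\int_{\R^2}\psi_\pm(f(v),H_f(v))\,dv=\zeta(2)$ when $\Delta(f)=\pm1$.
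Choose a nonnegative $\chi\in C_c^\infty(\R)$ whose integer translates sum to
$1$.  With $\pm$ the sign of $\Delta(f)$, put
\[
 \Psi(f)=T^{-2}\,\psi_\pm\Bigl(\frac{f_0}{|\Delta(f)|^{1/4}T^3},
 \frac{H_f(1,0)}{|\Delta(f)|^{1/2}T^2}\Bigr)\,
 \chi\Bigl(\frac{f_1}{3f_0}\Bigr),
\]
and let $W_\infty(f,g)=\vartheta(D/X)\Psi(f)\Psi(g)$.

At a prime $p$, let $W_p$ be the indicator of $p$-integral pairs, multiplied
by a weight $\varpi_p(f)$, and also by $1_{p\mid D}$ if $p\mid q$.  For
$p\notin S$ take
\[
 \varpi_p=\begin{cases}
 1,&p\nmid D,\\
 (p+1)/(p-1),&p\,\|\,D,\ p\nmid f_0,\\
 0,&\text{otherwise}.\end{cases}
\]
A form with $p\,\|\,D$ has exactly two roots modulo $p$.  So the average of
$\varpi_p$ over an $\SL_2(\Z_p)$-orbit is $1_{\Sigma_p}(D)$.  For $p\in S$,
take the indicator that $D\in\Sigma_p$ and that $v_p(f_0)$ is below a large
fixed bound.  Rescale it on each orbit to have this same average.  Put
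$W=\prod_vW_v$.

\begin{lemma}\label{lem:flags}
The sum of $W$ over the $\SL_2(\Z)^2$-class of an integral pair $(f,g)$ is at
most $X^{o(1)}$.  It vanishes unless $D\in\mathcal D$ and both forms are
irreducible.  If these conditions hold and the pair is not $T$-exceptional,
it equals $\vartheta(D/X)+O(X^{o(1)}T^{-1/2})$.
\end{lemma}

\begin{proof}
Summing over unipotent translates removes $\chi$.  For each form there
remains a sum over primitive $v\in\Z^2$ in an ellipse of area $O(T^2)$
centred at the origin.  There are $O(T^2)$ such vectors, which gives the
first assertion.

A reducible form of fundamental discriminant has a primitive root $v_0$ with
$\|\ell_f(v_0)\|=1$.  Every vector independent of $v_0$ then has norm
$\gg X^{1/2}$.  On the support, however, $f(v)\ne0$ and
$\|\ell_f(v)\|\ll X^{1/4}T$.  So the sum is empty.

For a pair that is not exceptional, both lattices have second minimum
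$O(X^{1/4}T^{1/2})$.  The weight $\prod_p\varpi_p$ is a combination of
$X^{o(1)}$ indicators of sublattices.  The last assertion follows from
\eqref{eq:lattice} and M\"obius inversion.
\end{proof}

The finite part of $W$ is invariant under $n\mapsto n+\widehat\Z$.  By the
choice of $\chi$, for $\bb\in\cB(\Q)$,
\begin{equation}\label{eq:Wz}
 \sum_{n\in\Q}W(z,n,\bb)=\prod_vW_{z,v}(\bb),\qquad
 W_{z,v}(\bb):=\int_{\Q_v}W_v(z,n,\bb)\,dn .
\end{equation}
Only integers $z\asymp Z$ contribute.  Put
$I_v(z)=|3z^3|_v\int W_{z,v}|\omega_\cB|_v$ and $I(z)=\prod_vI_v(z)$.

\begin{lemma}\label{lem:main-term}
We have $I_\infty(z)\ll X/Z$ and
\[
 \sum_zI(z)=\sum_{D\in\mathcal D}\vartheta(D/X)\,\bar r(D)\bar r(\nu D)
 +O\bigl((qT)^CX^{7/8}\bigr).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:jacobian}, $I_v$ is the density of $f_0$ for the measure
$W_v|\omega_{\mathcal Z}|_v$.  The form $\omega_{\mathcal Z}$ is the product
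of $dD$ and the Leray forms on $\{\Delta=D\}$ and $\{\Delta=\nu D\}$.  By
homogeneity, each Leray form pulls back under an orbit map to a gauge form on
$\SL_2$ that is independent of $D$.

For a fundamental discriminant over $\Z_p$, the sum of
$1/\#\mathrm{Stab}$ over $\SL_2(\Z_p)$-classes is $1$.  Indeed, there is one
class with trivial stabilizer if $D$ is a nonsquare, and there are three
classes with stabilizers of order $3$ otherwise.  Over $\R$ there is one
orbit, with stabilizer of order $1/\bar r(D)$.  The normalization of
$\psi_\pm$ cancels $\prod_p\vol\SL_2(\Z_p)$.  Therefore
\[
 \prod_v\int I_v(z)\,dz=\bar r(D)\bar r(\nu D)\cdot
 (\text{density of }\mathcal D)\cdot\int\vartheta(D/X)\,dD .
\]

It remains to replace the integral over $z$ by a sum.  The function
$I_\infty$ is smooth, with $I_\infty\ll X/Z$ and $I_\infty'\ll X/Z^2$.  For
$p\nmid6d_0q$, the factor $I_p(z)$ is a constant multiple of
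$\int\varpi_p\,df_1\,df_2\,df_3$.  This integral is $1-p^{-3}$ if $p\nmid z$,
and $(1-p^{-1})^2$ if $p\mid z$.  The remaining factors together have period
$O(q)$.  Expand $\prod_pI_p(z)$ as a divisor sum and use partial summation.
The usual count of squarefree integers then finishes the proof.
\end{proof}

\subsection{Periods}

Write $[\bG]=\bG(\Q)\backslash\bG(\A)$, and similarly for other groups, with
Tamagawa measures.  Then $[\bG]$ has measure $1$.  The algebra $E$ splits
exactly when $d_0=-3$, so $[\bH]$ has measure $\tau$ \cite{Ono}.

For fixed $z$ we construct functions $\phi_v\ge0$ on $\cM(\Q_v)$ whose
integral over the fibre above $\bb$ is $W_{z,v}(\bb)$.  For $p\notin S$ take
\[
 \phi_p=(\vol K_z)^{-1}\,1_{\cM_z}\,\varpi_p,
\]
with the extra factor $1_{p\mid D}$ if $p\mid q$.  This works by
Proposition~\ref{prop:local}(i),(ii).  At the remaining places,
Lemma~\ref{lem:rational} shows that the relevant fibres are nonempty.  There
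we multiply $W_{z,v}\circ\pi$ by a smooth cutoff having integral $1$ on each
of these fibres.  For $p\in S$ only finitely many $\phi_p$ occur as $z$
varies.

At infinity, the support of $W_{z,\infty}$ has $g^\circ$ bounded,
$|\Delta(g^\circ)|\asymp T^{-12}$ and $|x|\ll T^{-4}$.  Each of its points is
moved into a fixed compact subset of $\{\Delta\ne0\}$ by some
$\gamma\in\GL_2(\R)$ with $\|\gamma^{\pm1}\|\ll T^C$.  The group $\bH(\R)$
acts properly on planes with $\Delta\ne0$.  So the cutoff can be taken to be a
fixed compactly supported function of $\Pi$.  Then each derivative of
$\phi_\infty$ is bounded by a power of $T$.  Its support consists of
translates of a fixed frame by elements of $\bG(\R)$ of norm $O(T^C)$.

Put $\phi=\prod_v\phi_v$ and
$\mathcal E_\phi(\sg)=\sum_{\bw\in\cM(\Q)}\phi(\sg^{-1}\bw)$.  Unfolding,
Lemma~\ref{lem:rational} and \eqref{eq:Wz} give
\begin{equation}\label{eq:unfoldH}
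 \int_{[\bH]}\mathcal E_\phi=\sum_{(f,g):\ f_0=z}W(f,g).
\end{equation}
The stabilizer $\mathbf S$ of a frame in $\bG$ is an extension of
$\mathrm{Res}_{F/\Q}\SL_2$ by a unipotent group, where $F=\Q(\sqrt\nu)$.  It
has Tamagawa number $1$ and trivial $H^1$ over every field.  Weil's
integration formula \cite{Weil} and \eqref{eq:gauge} give
\begin{equation}\label{eq:unfoldG}
 \int_{[\bG]}\mathcal E_\phi=\int_{\cM(\A)}\phi=I(z).
\end{equation}
We compare the two integrals by means of the following result.

\begin{theorem}[{\cite[Theorem~1.5 and Appendix~A]{EMMV}}]\label{thm:EMMV}
Let $\iota:\widetilde\bH\to\bG$ be a homomorphism with finite kernel between
simply connected semisimple $\Q$-groups, whose image is a maximal connected
subgroup over $\overline\Q$.  For $\sg\in\bG(\A)$, give
$Y=\iota([\widetilde\bH])\sg$ its invariant probability measure.  Then
\[
 \Bigl|\int_Y\Phi-\int_{[\bG]}\Phi\Bigr|
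 \ll_\bG\vol(Y)^{-\kappa_0}\mathcal S(\Phi)
 \qquad\bigl(\Phi\in C_c^\infty([\bG])\bigr).
\]
Here $\vol(Y)^{-1}$ is the Haar measure of the part of
$\sg^{-1}\iota(\widetilde\bH(\A))\sg$ in a fixed relatively compact
neighbourhood of $1$, and $\mathcal S$ is an adelic Sobolev norm.  The
exponent $\kappa_0>0$ and the degree of $\mathcal S$ depend only on
$\dim\bG$.
\end{theorem}

The norm $\mathcal S(\Phi)$ is bounded by the suprema of finitely many
derivatives of $\Phi$, times fixed powers of its level and of the height of
its support.  Since $\dim\bG=28$ for every $d_0$, all these exponents are
absolute.  This uniformity is needed in Section~\ref{sec:bilinear}.

Our subgroup $\bH$ is maximal.  As an $\mathfrak{sl}_3$-module,
\[
 \mathfrak{so}_8=\mathfrak{sl}_3\oplus\mathrm{Sym}^3\oplus(\mathrm{Sym}^3)^*.
\]
An intermediate Lie algebra acts irreducibly on $V$.  It is therefore
reductive and self-dual as a module, so it contains both of the last two
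summands or neither.

Let $t\in\bG(\A)$ have component $t_z$ at each $p\notin S$, and $1$
elsewhere.  The probability measure on $[\bH]t$ is an average of the measures
on the sets $Y=\iota([\mathrm{SU}_3])ht$, with $h\in\bH(\A)$.  Conjugation by
$h$ preserves Haar measure, and $\mathrm{SU}_3\to\bH$ has degree $3$.  So
Proposition~\ref{prop:local}(iii) gives $\vol Y\ge z^{3-o(1)}$.  Therefore
\begin{equation}\label{eq:equi}
 \int_{[\bH]}\Phi(ht)\,dh=\tau\int_{[\bG]}\Phi
 +O\bigl(z^{-\kappa_0}\mathcal S(\Phi)\bigr).
\end{equation}

\subsection{Truncation in the cusp}

An element $\sg\in\bG(\A)$ defines the lattice
$V(\Q)\cap\sg_{\mathrm{fin}}\prod_pL_1$, with the norm
$\|\sg_\infty^{-1}(\cdot)\|$.  Let $C_0$ be a large absolute constant.  Choose
a smooth $\Xi_0:[\bG]\to[0,1]$ of bounded level and with bounded derivatives.
We require it to be $1$ where the first minimum of this lattice is at least
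$T^{-C_0}$, and $0$ where it is below $\frac12T^{-C_0}$.  Put
$\Xi(\sg)=\Xi_0(\sg t)$.

\begin{lemma}\label{lem:truncate}
We have
\[
 \sum_z\int_{[\bH]}\mathcal E_\phi\,\Xi
 =\sum_{D\in\mathcal D}\vartheta(D/X)\,r(D)r(\nu D)
 +O\bigl(X^{1+o(1)}T^{-1/2}\bigr)
\]
and $\int_{[\bG]}\mathcal E_\phi\,\Xi=(1+O(T^{-1}))I(z)$.
\end{lemma}

\begin{proof}
Inserting $\Xi$ in \eqref{eq:unfoldH} multiplies each term by a number in
$[0,1]$.  By Lemma~\ref{lem:flags} and Corollary~\ref{cor:cusp}, it suffices
to show that this number is $1$ unless the pair is $T$-exceptional.

Suppose that $\phi(h^{-1}\bw)\ne0$ and $\Xi(h)<1$, where $\pi(\bw)=\bb(f,g)$
and $W(f,g)\ne0$.  The lattice of $ht$ contains a vector $w_3\ne0$ of norm
below $T^{-C_0}$.  The rational numbers $Q(w_3)$ and $\tr(w_3w_i)$, for
$i=1,2$, have bounded denominators and size $O(T^{C-C_0})$.  So they vanish.
If $w_3$ lay in $\Pi$, its coordinates in the basis $\bw$ would vanish for
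the same reason.

Define $v,v'$ by \eqref{eq:vv}.  They are unchanged when $\bw$ and $w_3$ are
conjugated by $h$.  By Proposition~\ref{prop:local}(i) they are integral
outside $S$, and their denominators at $S$ are bounded.  Their size is
$O(X^{1/4}T^{C-C_0})$.  By Lemma~\ref{lem:complement}, they are not both zero
and $H_f(v)=H_g(v')$.  The Hessians are anisotropic, so neither is zero.

No prime outside $S$ divides both $z$ and $D$.  So after clearing
denominators and adjusting the sign of $v'$, we may apply
Lemma~\ref{lem:common} with the set $S'$.  The coefficients of
$\ell_f,\ell_g$ are $O(X^{1/4}T^C)$.  We obtain
$T(\beta_f,\beta_g)\gg T^{2(C_0-C)}$, so the pair is exceptional.

For the second formula, unfold as in \eqref{eq:unfoldG}.  The inner integral
is $\int_{[\mathbf S]}\Xi_0(s\sg)\,ds$.  Here $\sg$ may be chosen with finite
part in a fixed compact set, and with $\|\sg_\infty\|\ll T^C$.  By reduction
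theory for $\SL_2$ over $F$, the points of $[\mathbf S]$ with first minimum
below $\xi$ have measure $O(\xi)$.  The inner integral is therefore
$1+O(T^{C-C_0})$.
\end{proof}

\subsection{Truncation of the level}

Expand
\[
 \prod_{p\notin S}\varpi_p=\sum_m\lambda_m,\qquad
 \lambda_m=\prod_{p\mid m}(\varpi_p-1),
\]
over squarefree $m$ prime to $6d_0$.  Correspondingly write
$\phi=\sum_m\phi^m$, and put $\phi^>=\sum_{m>T}|\phi^m|$.  Note that
$\lambda_m=0$ unless $m\mid D$.

\begin{lemma}\label{lem:tail}
We have
\[
 \int_{\cM(\A)}\phi^1\le\frac{X^{1+o(1)}}Z,\qquad
 \int_{\cM(\A)}\phi^>\le\frac{X^{1+o(1)}}{ZT^{1/2}},\qquad
 \sum_{z^\sharp\le T^{1/36}}\int_{[\bH]}\mathcal E_{\phi^>}
 \le\frac{X^{1+o(1)}}{T^{1/36}}.
\]
\end{lemma}

\begin{proof}
The first bound follows from Proposition~\ref{prop:local}(iii) and
$I_\infty\ll X/Z$.  In $\cM_z$, the condition $p\mid D$ has measure $O(1/p)$.
If $p\nmid z$, the condition $p^2\mid D$ has measure $O(p^{-2})$, because the
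divisor $\Delta=0$ is reduced.  So the integral of $|\varpi_p-1|$ over
$\cM_z$ is $O(\gcd(p,z)p^{-2})$.  Summing over $m>T$ gives the second bound.

For the third, unfold and use Proposition~\ref{prop:local}(i),(ii),(iv).  The
sum is at most
\begin{equation}\label{eq:tail}
 X^{o(1)}T^{1/36}\sum_{(f,g)}W_\infty(f,g)\,\ct(g)^2\sum_{m>T}|\lambda_m|,
\end{equation}
taken over all integral pairs.  Write $D=D_0l^2$, with $D_0$ fundamental or
$1$.  If $\ct(g)=c$, then up to bounded factors $l=c^2l'$ for an integer
$l'$.  Apply \eqref{eq:orders} to $f$ and to $g/c$, and sum over $D_0$ by
Corollary~\ref{cor:cusp}.  The classes with $l\ge L$, weighted by
$\ct(g)^2$, number at most
\[
 X^{1+o(1)}\sum_{c^2l'\gg L}
 \frac{c^2\,(c^2l')^{1/3}\,l'^{1/3}}{(c^2l')^2}
 \le X^{1+o(1)}L^{-1/6}.
\]
The sum of $W_\infty$ over any one class is $O(1)$.

Factor $m=m_1m_2m_3$.  Here $m_1$ contains the primes with $p^2\mid D$, and
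$m_2$ contains the other primes dividing $z$.  One of the factors exceeds
$T^{1/3}$.  If it is $m_1$, the preceding estimate saves $T^{-1/18}$.  If it
is $m_3$, then $|\lambda_m|\le X^{o(1)}T^{-1/3}$.  If it is $m_2$, the
vectors $v$ with $m_2\mid f(v)$ lie in $X^{o(1)}$ lattices of index $m_2$.
Each has $O(1+T^2/m_2)$ primitive points in the support, which again saves
$T^{-1/3}$.  So \eqref{eq:tail} is at most $X^{1+o(1)}T^{-1/36}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:level}]
For $m\le T$ put $\Phi(\sg)=\mathcal E_{\phi^m}(\sg t^{-1})\Xi_0(\sg)$.  The
discriminant $D$ is a polynomial in the coordinates of $L_z$ with
$p$-integral coefficients for $p\notin S$.  Hence $\Phi$ has level
$O(m^2q^2)$.  On the support of $\Xi_0$, the sum defining $\Phi$ has
$O(T^C)$ nonzero terms.  The normalizing factors $(\vol K_z)^{-1}$ have
product $z^{3+o(1)}$.  Thus $\mathcal S(\Phi)\le z^{3+o(1)}(qT)^C$.

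Sum \eqref{eq:equi} over $m\le T$ and $z\asymp Z$.  The total error is at
most $(qT)^CX^{1-\kappa_0/5}$.  For $z^\sharp\le T^{1/36}$,
Lemma~\ref{lem:tail} restores the terms $m>T$ on both sides.

There are $O(ZT^{-1/72})$ other values of $z$.  On $[\bH]$ we have
$\mathcal E_\phi\le X^{o(1)}\mathcal E_{\phi^1}$.  So \eqref{eq:equi} with
$m=1$, together with Lemma~\ref{lem:tail}, bounds their contribution to both
sides.  Lemmas~\ref{lem:main-term} and~\ref{lem:truncate} now give
\[
 \sum_{D\in\mathcal D}\vartheta(D/X)
 \bigl(r(D)r(\nu D)-\tau\bar r(D)\bar r(\nu D)\bigr)
 \ll X^{1+o(1)}T^{-1/72}+(qT)^CX^{1-\delta}.
\]
Take $\eta$ small.  Since $r\ge0$, we may approximate the indicator of
$\pm[1,2]$ from above and below by functions $\vartheta$, at a cost
$O(X/T)$.  A dyadic summation completes the proof.
\end{proof}

\section{Bilinear forms in \texorpdfstring{$3$}{3}-torsion}\label{sec:bilinear}

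We first insert divisor weights into Theorem~\ref{thm:level}, then localize
to boxes, and finally prove Theorem~\ref{thm:bilinear}.  Implied constants in
this section are absolute.  Put $h(n)=\mu^2(2n)h_3(\varepsilon n)$, so that
$|\rho|\le h$.  Let $\cK$ be a finite set of odd squarefree positive
integers, and assume that $N$ is large in terms of $\cK$.

\subsection{Multiplicative weights}

The next lemma uses the decomposition of Erd\H os and Shiu \cite{Sh}.

\begin{lemma}\label{lem:shiu}
Let $a_n=h(mn)^2$ with $m\in\cK$, or let
$a_n=|\sum_{m\in\cK}\xi_m\rho(mn)|^2$ with $\sum|\xi_m|^2=1$.  If $G$ is
multiplicative and $0\le G(p)\le4$, then
\[
 \sum_{n\le N}a_nG(n)\ll N\exp\Bigl(\sum_{p\le N}\frac{G(p)-1}p\Bigr).
\]
\end{lemma}

\begin{proof}
For $m\ne m'$, apply Theorem~\ref{thm:level} and \eqref{eq:DH} with
$d_0=mm'/\gcd(m,m')^2>1$.  This gives
\[
 \sum_{n\le N,\ l\mid n}\rho(mn)\rho(m'n)=O_\cK(l^CN^{1-\delta}).
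\]
For the diagonal terms, Scholz's theorem \cite{Sc} gives
$h_3(d)^2\le3h_3(d)h_3(-3d)$.  By the case $d_0=-3$, this majorant has mean
$10$ on squarefree multiples of $l$, with an error of the same shape.  An
upper-bound sieve therefore yields an absolute $\delta_1>0$ such that
\begin{equation}\label{eq:sifted}
 \sum_{\substack{n\le N,\ l\mid n\\ p\mid n/l\ \Rightarrow\ p>y}}a_n
 \ll\frac N{l\log y}\qquad(l\le N^{\delta_1},\ 1<y\le N^{\delta_1}).
\end{equation}

Only squarefree $n$ occur.  List the prime factors of $n$ in increasing
order, and let $l$ be the longest initial product not exceeding
$N^{\delta_1}$.  If all prime factors of $n/l$ exceed $N^{\delta_1/2}$, then
$G(n)\ll G(l)$, and \eqref{eq:sifted} gives the required bound.

Otherwise $l>N^{\delta_1/2}$, and the least prime factor of $n/l$ lies in
$(N^{1/(i+1)},N^{1/i}]$ for some $i$.  Then $G(n)\ll4^iG(l)$, and $l$ is
$N^{1/i}$-smooth.  Rankin's method with exponent $4i/(\delta_1\log N)$ bounds
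the sum of $G(l)/l$ over such $l$ by
$O(e^{-2i}\exp\sum_{p\le N}G(p)/p)$.  Since $\sum_ii\,4^ie^{-2i}$ converges,
\eqref{eq:sifted} finishes the proof.
\end{proof}

\subsection{Localization to boxes}

Define
\[
 s_m(A,B)=\frac1{AB}\sum_{a\sim A,\ b\sim B}h(mab)^2,\qquad
 t_\cK(A,B)=\max_{\|\xi\|_2=1}\frac1{AB}\sum_{a\sim A,\ b\sim B}
 \Bigl|\sum_{m\in\cK}\xi_m\rho(mab)\Bigr|^2 .
\]

\begin{lemma}\label{lem:boxes}
We have $\Exp_As_m^2\ll1$ for $m\in\cK$, and
$\Exp_At_\cK\ll(\#\cK)^{12/13}$.
\end{lemma}

\begin{proof}
Put $L=\log N$ and $\tau(n,\theta)=\sum_{a\mid n}a^{i\theta}$.  As in
Hooley's work \cite{Ho}, positivity of the Fej\'er kernel gives, for
squarefree $n$ and $1\le K\le L$,
\begin{equation}\label{eq:fejer}
 \#\{a\sim A:a\mid n\}
 \ll\int_{-1}^1(1-|\theta|)\tau(n,\theta)A^{-i\theta}\,d\theta
 \ll\frac KL2^{\omega(n)}+e(n,A).
\end{equation}
Here $e(n,A)$ is the absolute value of the integral over $|\theta|\ge K/L$.
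By Bessel's inequality,
\[
 \bigl(\Exp_Ae(n,A)^2\bigr)^{1/2}\ll\sum_\Theta
 \Bigl(\frac\Theta L\Bigr)^{1/2}
 \Bigl(\frac1\Theta\int_\Theta^{2\Theta}|\tau(n,\theta)|^2d\theta\Bigr)^{1/2},
\]
where $\Theta$ runs dyadically from $K/L$ to $1$.

Let $G_0$ be multiplicative, with $G_0(p)=2$ for $\log p\le1/\Theta$ and
$G_0(p)=\sqrt2$ otherwise.  The last square root is at most
\[
 G_0(n)+\frac1\Theta\int_\Theta^{2\Theta}
 \frac{|\tau(n,\theta)|^2}{G_0(n)}\,d\theta .
\]
The integrand is multiplicative.  It is at most $2$ at the small primes, and
equals $\sqrt2(1+\cos(\theta\log p))$ at the others.  By the prime number
theorem, the sum of $\cos(\theta\log p)/p$ over the latter primes is $O(1)$.
So for both terms the exponential in Lemma~\ref{lem:shiu} is
$O(\Theta^{-1}(L\Theta)^{\sqrt2-1})$.  It follows that
\[
 \sum_{n\le4N}h(mn)^2\bigl(\Exp_Ae(n,A)^2\bigr)^{1/2}
 \ll N\sum_\Theta(L\Theta)^{\sqrt2-3/2}\ll NK^{-1/12}.
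\]

Lemma~\ref{lem:shiu} with $G=2^\omega$ handles the first term of
\eqref{eq:fejer}, uniformly in $\xi$.  Taking $K=1$ and using Minkowski's
inequality gives $\Exp_As_m^2\ll1$.  For $t_\cK$, bound the square by
$\sum_mh(mn)^2$ in the term containing $e(n,A)$.  This gives
$\Exp_At_\cK\ll K+\#\cK\cdot K^{-1/12}$.  Take $K=(\#\cK)^{12/13}$.
\end{proof}

\subsection{Moving small primes}

\begin{proof}[Proof of Theorem~\ref{thm:bilinear}]
We have $\|\rho\|_{A,B}^4\le s_1^2$.  By Lemma~\ref{lem:boxes}, it suffices
to prove that $\Exp_A\|\rho\|_{A,B}\to0$.

Fix a large integer $k$.  A \emph{block} is a set of at least $k^{13}$ odd
primes in an interval $(y,(1+1/k)y]$.  Choose disjoint finite sets
$\mathcal P_1,\dots,\mathcal P_k$, each a disjoint union of blocks, with
$\cL_i=\sum_{p\in\mathcal P_i}1/p\ge k^3$.  Let $\omega_i(a)$ count the
primes of $\mathcal P_i$ dividing $a$.  Call $a$ \emph{typical} if
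$|\omega_i(a)/\cL_i-1|\le1/k$ for all $i$.

The indicator of atypical integers is at most the sum of
$u^{\omega_i(a)-u\cL_i}$ over $i$ and over $u=1\pm1/k$.  Sum this over
$a\mid n$ and apply Lemma~\ref{lem:shiu}.  The terms with $a$ or $b$ atypical
then contribute $O(ke^{-k/4})$ to $\Exp_As_1$.  So we need only bound
\[
 \Sigma=\Exp_A\frac1N\sum_{a\sim A,\ b\sim B}\alpha_A(a)\beta_A(b)\rho(ab),
\]
where $\alpha_A,\beta_A$ are normalized as in the definition of
$\|\rho\|_{A,B}$ and are supported on typical integers.

Consider tuples $(a,p_1,\dots,p_k,b)$ with $p_i\in\mathcal P_i$, and view
$\rho(ap_1\cdots p_kb)$ as a function on them.  A \emph{cell} is a product of
dyadic intervals for $a,b$ and of one block for each $p_i$.  We keep the
cells on which the product is $\asymp N$.  Their total size is
$\asymp N\log N\prod\cL_i$.  Let $\Exp$ denote the average over these cells,
weighted by size.  Give each cell its uniform probability measure.  For
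$0\le j\le k$, let $c_j$ be the operator norm of $\rho$ on the cell for the
partition
\[
 (a,p_1,\dots,p_j\mid p_{j+1},\dots,p_k,b).
\]

In $\Sigma$, extract $p_1,\dots,p_j$ from the first variable and the other
primes from the second.  Divide $\alpha_A$ and $\beta_A$ by the numbers of
ways to do so.  By typicality, these numbers are within absolute factors of
the corresponding products of the $\cL_i$.  A cell meets $O(1)$ of the
intervals $[A,2A)$, because $(1+1/k)^k$ is bounded.  The Cauchy--Schwarz
inequality over the cells now gives
\begin{equation}\label{eq:each-cut}
 |\Sigma|^2\ll\Exp\,c_j^2\qquad(0\le j\le k).
\end{equation}

On a fixed cell, choose leading singular vectors $u_j,v_j$ for the $j$-th
partition, and put $\rho_j=c_j\,u_j\otimes v_j$.  This is the orthogonal
projection of $\rho$ onto $u_j\otimes L^2$, and also onto $L^2\otimes v_j$.
For $i<j$, the projections onto $u_i\otimes L^2$ and $L^2\otimes v_j$ act on
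disjoint sets of variables, so they commute.  Hence
$c_{ij}:=\langle\rho_i,\rho_j\rangle$ is the squared norm of the projection
of $\rho$ onto $u_i\otimes L^2\otimes v_j$.

It follows that $c_{ij}$ is at most the squared operator norm for the
partition separating $p_{i+1},\dots,p_j$ from all other variables.  Fix the
other primes, and let $\cK$ be the resulting set of products
$p_1\cdots p_k$.  That squared norm is at most the average of
$t_\cK/\#\cK$ over the fixed primes.  As $\#\cK\ge k^{13}$,
Lemma~\ref{lem:boxes} gives
\[
 \Exp\,c_{ij}\ll1/k,\qquad \Exp\|\rho\|_2^2\ll1
\]
for all large $N$.  Finally,
\[
 \sum_jc_j^2=\Bigl\langle\rho,\sum_j\rho_j\Bigr\rangle
 \le\|\rho\|_2\Bigl((k+1)\|\rho\|_2^2+2\sum_{i<j}c_{ij}\Bigr)^{1/2}.
\]
Thus $\Exp\sum_jc_j^2\ll k^{1/2}$.  Averaging \eqref{eq:each-cut} over $j$
gives $\Sigma\ll k^{-1/4}$, and $k$ is arbitrary.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

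\subsection{A fixed twist}

\begin{proof}[Proof of Theorem~\ref{thm:pairs}]
Expand $h_3(d)h_3(d_0d)=(1+r(d))(1+r(d_0d))$.  By \eqref{eq:DH} and
Theorem~\ref{thm:level} with $q=1$, its mean is
\[
 1+\bar r(d)+\bar r(d_0d)+\tau\,\bar r(d)\bar r(d_0d)+O_{d_0}(X^{-\delta}).
\]
For $d_0=-3$ the main term is $1+1+\frac13+1=\frac{10}3$.
\end{proof}

\subsection{The family of all biquadratic fields}

A biquadratic field with an ordering of its quadratic subfields has a unique
presentation
\[
 \Q(\sqrt{\varepsilon_1bc}),\qquad\Q(\sqrt{\varepsilon_2ca}),\qquad
 \Q(\sqrt{\varepsilon_3ab}).
\]
Here $a,b,c$ are positive, $abc$ is odd and squarefree, and the
$\varepsilon_i\in\{\pm1,\pm2\}$ have square product.  Fix the
$\varepsilon_i$ and the classes of $a,b,c$ modulo $4$.  Then the signature is
fixed, and the discriminant is a constant multiple of $(abc)^2$.  The number
of such triples with $abc\le Y$ is asymptotic to a positive constant times
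$Y\log^2Y$; compare \cite{Ba}.  It suffices to treat each of these finitely
many subfamilies.

A triple can fail to define a biquadratic field only if two of $a,b,c$ equal
$1$.  By Lemma~\ref{lem:shiu}, these triples contribute $O(Y)$ to the sums
below.  Let $h^{(i)}$ and $\rho^{(i)}$ be the functions $h$ and $\rho$ formed
with $\varepsilon_i$.

\begin{lemma}\label{lem:triangle}
Let $\vartheta\in C_c^\infty(0,\infty)$, and let $|u_i|\le h^{(i)}$ for
$i=1,2$.  With $a,b,c$ restricted to the given classes modulo $4$,
\[
 \sum_{a,b,c}\vartheta(abc/Y)\,u_1(bc)\,u_2(ca)\,\rho^{(3)}(ab)
 =o(Y\log^2Y).
\]
\end{lemma}

\begin{proof}
Split the sum into dyadic boxes with $ABC\asymp Y$, and separate the
variables in $\vartheta$ by Mellin inversion.  For fixed $c$, the sum over
$a,b$ is a bilinear form in $\rho^{(3)}$.  After the Cauchy--Schwarz
inequality in $c$, a box contributes
\[
 \ll Y\,\|\rho^{(3)}\|_{A,B}\;s_1^{(1)}(B,C)^{1/2}\,s_1^{(2)}(C,A)^{1/2}.
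\]
Any two of $A,B,C$ determine the third up to $O(1)$ choices.  Sum over the
boxes using H\"older's inequality with exponents $2,4,4$.  The result follows
from Theorem~\ref{thm:bilinear} and Lemma~\ref{lem:boxes}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:biquad}]
We have $\#\Cl_K[3]=h^{(1)}(bc)\,h^{(2)}(ca)\,h^{(3)}(ab)$, and the right
side vanishes unless $abc$ is odd and squarefree.  Write
\[
 h^{(i)}(n)=(1+\bar r(\varepsilon_i))\mu^2(2n)+\rho^{(i)}(n).
\]
By Lemma~\ref{lem:triangle} and symmetry, every term containing some
$\rho^{(i)}$ is negligible.  The smoothly weighted mean is therefore
$\prod_i(1+\bar r(\varepsilon_i))+o(1)$.  Positivity and dyadic summation
remove the smoothing.  For a real field all $\varepsilon_i$ are positive.
For an imaginary field exactly two are negative.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:prop}]
Let $\Exp$ denote a smoothly weighted average over one subfamily.  Put
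$r=r(\varepsilon_3ab)$, and let $u=u_1(bc)u_2(ca)$ be a product of two
indicator functions.  Lemmas~\ref{lem:triangle} and~\ref{lem:boxes} give
\[
 \Exp(ru)=\bar r(\varepsilon_3)\,\Exp u+o(1),\qquad \Exp\,r^2\ll1 .
\]
Since $r$ is either $0$ or at least $2$, Markov's inequality and the
Cauchy--Schwarz inequality give
\[
 \Exp(1_{r=0}\,u)\ge\bigl(1-\tfrac12\bar r(\varepsilon_3)\bigr)\Exp u-o(1),
 \qquad
 \Exp(1_{r>0}\,u)\gg(\Exp u)^2-o(1).
\]
Apply these inequalities to the three subfields in turn.  The first yields
$(5/6)^3$ for real fields and $\frac12\cdot\frac12\cdot\frac56$ for imaginary
fields.  The second yields the last assertion.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} A.~M. Baily, \emph{On the density of discriminants of quartic
fields}, J. Reine Angew. Math. \textbf{315} (1980).

\bibitem{Bh1} M.~Bhargava, \emph{Higher composition laws I}, Ann. of Math.
\textbf{159} (2004).

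\bibitem{Bh2} M.~Bhargava, \emph{The density of discriminants of quartic
rings and fields}, Ann. of Math. \textbf{162} (2005).

\bibitem{BST} M.~Bhargava, A.~Shankar and J.~Tsimerman, \emph{On the
Davenport--Heilbronn theorems and second order terms}, Invent. Math.
\textbf{193} (2013).

\bibitem{BTT} M.~Bhargava, T.~Taniguchi and F.~Thorne, \emph{Improved error
estimates for the Davenport--Heilbronn theorems}, Math. Ann. \textbf{389}
(2024); arXiv:2107.12819.

\bibitem{BR} M.~Borovoi and Z.~Rudnick, \emph{Hardy--Littlewood varieties and
semisimple groups}, Invent. Math. \textbf{119} (1995).

\bibitem{BSZ} J.~Bourgain, P.~Sarnak and T.~Ziegler, \emph{Disjointness of
Moebius from horocycle flows}, Dev. Math. \textbf{28}, Springer, 2013.

\bibitem{By} D.~Byeon, \emph{Class numbers of quadratic fields $\Q(\sqrt D)$
and $\Q(\sqrt{tD})$}, Proc. Amer. Math. Soc. \textbf{132} (2004).

\bibitem{CL} H.~Cohen and H.~W. Lenstra, Jr., \emph{Heuristics on class
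groups of number fields}, Lecture Notes in Math. \textbf{1068}, Springer,
1984.

\bibitem{CM} H.~Cohen and J.~Martinet, \emph{\'Etude heuristique des groupes
de classes des corps de nombres}, J. Reine Angew. Math. \textbf{404} (1990).

\bibitem{DW1} B.~Datskovsky and D.~J. Wright, \emph{The adelic zeta function
associated to the space of binary cubic forms II}, J. Reine Angew. Math.
\textbf{367} (1986).

\bibitem{DW2} B.~Datskovsky and D.~J. Wright, \emph{Density of discriminants
of cubic extensions}, J. Reine Angew. Math. \textbf{386} (1988).

\bibitem{DH} H.~Davenport and H.~Heilbronn, \emph{On the density of
discriminants of cubic fields II}, Proc. Roy. Soc. London Ser. A \textbf{322}
(1971).

\bibitem{Du} P.~Dutarte, \emph{Compatibilit\'e avec le Spiegelungssatz de
probabilit\'es conjecturales sur le $p$-rang du groupe des classes}, Publ.
Math. Fac. Sci. Besan\c con, 1984.

\bibitem{EMMV} M.~Einsiedler, G.~Margulis, A.~Mohammadi and A.~Venkatesh,
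\emph{Effective equidistribution and property $(\tau)$}, J. Amer. Math. Soc.
\textbf{33} (2020); arXiv:1503.05884.

\bibitem{EV} J.~S. Ellenberg and A.~Venkatesh, \emph{Local-global principles
for representations of quadratic forms}, Invent. Math. \textbf{171} (2008).

\bibitem{Hai} D.~Haile, \emph{On the Clifford algebra of a binary cubic
form}, Amer. J. Math. \textbf{106} (1984).

\bibitem{HBP} D.~R. Heath-Brown and L.~B. Pierce, \emph{Averages and moments
associated to class numbers of imaginary quadratic fields}, Compos. Math.
\textbf{153} (2017).

\bibitem{Hee} N.~Heerema, \emph{An algebra determined by a binary cubic
form}, Duke Math. J. \textbf{21} (1954).

\bibitem{Ho} C.~Hooley, \emph{On a new technique and its applications to the
theory of numbers}, Proc. London Math. Soc. \textbf{38} (1979).

\bibitem{II} J.~Iskander and H.~R. Iyer, \emph{On the average size of
$3$-torsion in class groups of $C_2\wr H$-extensions}, arXiv:2407.19554.

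\bibitem{Ka} I.~K\'atai, \emph{A remark on a theorem of H.~Daboussi}, Acta
Math. Hungar. \textbf{47} (1986).

\bibitem{Ko} T.~Komatsu, \emph{An infinite family of pairs of quadratic
fields $\Q(\sqrt D)$ and $\Q(\sqrt{mD})$ whose class numbers are both
divisible by $3$}, Acta Arith. \textbf{104} (2002).

\bibitem{LOWW} R.~J. Lemke Oliver, J.~Wang and M.~M. Wood, \emph{The average
size of $3$-torsion in class groups of $2$-extensions}, arXiv:2110.07712.

\bibitem{Ono} T.~Ono, \emph{On the relative theory of Tamagawa numbers}, Ann.
of Math. \textbf{82} (1965).

\bibitem{PR} V.~Platonov and A.~Rapinchuk, \emph{Algebraic groups and number
theory}, Academic Press, 1994.

\bibitem{Sc} A.~Scholz, \emph{\"Uber die Beziehung der Klassenzahlen
quadratischer K\"orper zueinander}, J. Reine Angew. Math. \textbf{166}
(1932).

\bibitem{Sh} P.~Shiu, \emph{A Brun--Titchmarsh theorem for multiplicative
functions}, J. Reine Angew. Math. \textbf{313} (1980).

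\bibitem{Weil} A.~Weil, \emph{Adeles and algebraic groups}, Birkh\"auser,
1982.

\bibitem{XZ} Y.~Xu and X.~Zhu, \emph{Asymptotic independence of class-group
$4$-ranks in correlated pairs of imaginary quadratic fields},
arXiv:2608.00387.

\end{thebibliography}

\end{document}
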